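\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newtheorem{Lem}{Lemma}
\newtheorem{Theo}{Theorem}
\begin{document}
\title{Quadratic polynomials modulo one in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $F(x)=\alpha x^2+\beta x+\gamma$ be a real polynomial, and write $A(N,I)$ for the number of positive integers $n\leq N$ such that $F(n)$ lies in the interval $I$ modulo 1. For irrational $\alpha$ and fixed $I$, Weyl \cite{Weyl} proved that $A(N,I)\sim N|I|$. His method, as developed by Vinogradov \cite{Vin}, gives the same formula for $|I|\geq N^{-1/2+\varepsilon}$ whenever $\alpha$ has a convergent with denominator between $N$ and $N^{3/2}$; see \cite{Baker} for an account of the method. In particular, the inequality
\[
\|F(n)\|<n^{-1/2+\varepsilon}
\]
has infinitely many solutions. Heilbronn \cite{Hei} for $\beta=\gamma=0$, and Schmidt \cite{Sch} for $\gamma=0$, obtained the exponent $\frac12$ uniformly in the coefficients. For $\beta=\gamma=0$, Zaharescu \cite{Zah} replaced it by $\frac23$, and by $\frac47$ in the uniform problem, but his construction depends on the homogeneity of $F$.

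For general $F$, the length $N^{-1/2}$ is what square root cancellation in each Weyl sum gives. As far as we know, it has not been passed even for $\alpha=\sqrt2$, and it has remained open whether $\liminf n^{1/2}\|F(n)\|=0$ for every $F$ with irrational leading coefficient. Hille \cite{Hille} recently determined the pair correlation of $\alpha n^2$ for all $\alpha$ of irrationality exponent less than 3, but pair correlation concerns short intervals on average only. Here we answer the question affirmatively, and show that equidistribution holds in every interval somewhat shorter than $N^{-1/2}$. The gain is a power of the logarithm; we do not improve the exponent $\frac12$ itself.

Put $L=\log N$, and suppose that $r\geq1$ and $r'$ are integers with
\begin{equation}\label{eq:approx}
|r\alpha-r'|\leq r^{-1},\qquad (r,r')=1.
\end{equation}

\begin{Theo}\label{thm:short}
Fix $\eta,\varepsilon>0$, and assume \eqref{eq:approx} with $N^{1+\eta}\leq r\leq N^{3/2-\eta}$. Then, as $N\to\infty$,
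\[
A(N,I)=(1+o(1))N|I|\qquad\big(N^{-1/2}L^{-3/8+\varepsilon}\leq|I|\leq1\big),
\]
uniformly in $F$ and $I$.
\end{Theo}

If $\alpha$ is irrational, we may take for $r$ the denominator of any large convergent, and $N=[r^{4/5}]$. If the irrationality exponent of $\alpha$ is less than $\frac52$ and $\eta$ is small, Dirichlet's theorem with parameter $N^{3/2-\eta}$ supplies an admissible $r$ for every large $N$. Thus Theorem~\ref{thm:short} has the following consequence.

\begin{Theo}\label{thm:approx}
Let $\alpha$ be irrational, let $\beta,\gamma$ be real, and let $\varepsilon>0$. Then
\[
\|\alpha n^2+\beta n+\gamma\|<n^{-1/2}(\log n)^{-3/8+\varepsilon}
\]
for infinitely many positive integers $n$. If $\alpha$ has irrationality exponent less than $\frac52$, for instance if $\alpha$ is algebraic, then all gaps between $F(1),\ldots,F(N)$ modulo $1$ are $\mathcal O_{\alpha,\varepsilon}(N^{-1/2}L^{-3/8+\varepsilon})$.
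\end{Theo}

Fix a smooth real function $w$ supported in $[-2,2]$, and set
\[
S(k)=\sum_{n\in\mathbb Z}w(n/N)e(kF(n)),\qquad e(x)=e^{2\pi ix}.
\]
Theorem~\ref{thm:short} comes from cancellation between these sums for different $k$.

\begin{Theo}\label{thm:main}
Let $H\leq N$, and assume \eqref{eq:approx} with $N^{1+\eta}\leq r\leq HN^{1-\eta}$. Then for all $H'\leq H$,
\[
\sum_{1\leq k\leq H'}S(k)\ll_{\eta,\varepsilon,w} HN^{1/2}L^{-3/8+\varepsilon}.
\]
\end{Theo}

To deduce Theorem~\ref{thm:short}, take $\varepsilon$ small. After subdividing $I$ and changing $\gamma$, we may assume that $I=[0,\delta)$ with $\delta\asymp N^{-1/2}L^{-3/8+\varepsilon}$. For a fixed smooth real function $\psi$ of compact support, Poisson summation gives
\[
\sum_{n,j\in\mathbb Z}w(n/N)\psi\Big(\frac{F(n)+j}{\delta}\Big)=\delta\sum_{k\in\mathbb Z}\widehat\psi(\delta k)S(k).
\]
The term $k=0$ is $\delta N(\int\psi\int w+o(1))$. By Theorem~\ref{thm:main}, the sum of $S(k)$ over $1\leq k\leq t$ is $\ll(t+\delta^{-1})N^{1/2}L^{-3/8+\varepsilon/2}$ for $t\leq N$, and it is trivially $\ll tN$ for $t>N$. Since $S(-k)=\overline{S(k)}$ and $\widehat\psi\,'$ decays rapidly, partial summation shows that the terms $k\neq0$ contribute $\ll N^{1/2}L^{-3/8+\varepsilon/2}=o(\delta N)$. It remains to let $w$ and $\psi$ approach the indicator function of $[0,1]$ from above and from below.

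To prove Theorem~\ref{thm:main} we write $k=mpq$ with primes $p$ and $q$ of very different sizes. The use of two such primes is due to Hille \cite{Hille}, who showed in this way that the lattices attached to $k\alpha$, $k\leq N$, are equidistributed. We also take from him the use of Hooley's function in Lemma~\ref{lem:cusp} and the determinant argument in Lemma~\ref{lem:count}. Our range of $k$ is much shorter, and we must keep the phase of $S(k)$ for arbitrary $\beta$ and $\gamma$. The cancellation will come from Legendre symbols, and a count of integer matrices takes the place of his bounds for Hecke operators. Extracting one prime factor to obtain a bilinear sum is an older device; see \cite{Katai} and \cite{MR}.

From now on we assume the hypotheses of Theorem~\ref{thm:main}, which imply $H\geq N^{2\eta}$. We take $\varepsilon$ small and $N$ large, and write $s(k)=N^{-1/2}S(k)$. Let $z$ be the least power of 2 with $z\geq\exp(L^\varepsilon)$, and $Z$ the largest power of 2 with $Z\leq N^{\eta/10}$. For real $\theta$ and $Y>1$, let $\lambda(\theta,Y)$ be the minimum on $\mathbb Z^2\setminus\{0\}$ of the norm
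\begin{equation}\label{eq:norm}
(x,y)\mapsto\max\big(|x|/Y,\;Y|x\theta-y|\big).
\end{equation}
By Minkowski's second theorem, the product of the two successive minima lies in $[\frac12,1]$. Recall that in the plane the successive minima are attained by a basis.

\begin{Lem}\label{lem:cusp}
Let $HZ^{-2}\leq M\leq H$, $N\leq Y\leq NZ$ and $K\geq1$. The number of positive integers $m\leq M$ with $\lambda(m\alpha,Y)\leq K^{-1}$ is
\[
\ll M\big(L^\varepsilon K^{-2}+N^{-\eta/2}K^{-1}\big).
\]
\end{Lem}

\begin{proof}
Let $\Delta(n)$ be Hooley's function, the largest number of divisors of $n$ in an interval $(t,et]$. It satisfies $\Delta(gn)\leq\tau(g)\Delta(n)$, where $\tau$ is the divisor function. Tenenbaum \cite{Ten} proved that $\sum_{n\leq x}\Delta(n)\ll x(\log x)^\varepsilon$ for every $\varepsilon>0$. The theorem of Nair and Tenenbaum \cite[Theorem 1]{NT}, applied to one linear polynomial, therefore gives
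\begin{equation}\label{eq:NT}
\sum_{0\leq i\leq U}\Delta(ui+v)\ll\frac{u}{\varphi(u)}\frac{U}{\log U}\sum_{n\leq2U}\frac{\Delta(n)}n\ll U(\log U)^{\varepsilon/2}
\end{equation}
for fixed $B$, large $U$, and coprime positive integers $u,v\leq U^B$.

Consider the integers $m$ in question that lie in $(M'/2,M']$, where $M'\leq M$. Each divides some $n$ with
\[
1\leq n\leq X:=M'Y/K,\qquad\|n\alpha\|\leq\delta:=1/(KY).
\]
Hence their number is at most the sum of $\Delta(n)$ over these $n$. Choose a basis of $\mathbb Z^2$ attaining the successive minima $\lambda_1\leq\lambda_2$ of the norm $\max(|n|/X,|n\alpha-y|/\delta)$. The first coordinates $u,v$ of the basis vectors are coprime, and each of our $n$ has the form $ui+vj$ with $|i|\leq U=C/\lambda_1$ and $|j|\leq V=C/\lambda_2$, for an absolute constant $C$. We have $UV\asymp X\delta=M'K^{-2}$. By \eqref{eq:approx}, a non-zero integer pair $(n,y)$ satisfies $|n|>r/2$ or $|n\alpha-y|\geq1/(2r)$. Thus
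\[
U\ll\frac Xr+r\delta\ll\frac{MZ^2N^{-\eta}}K\leq\frac{MN^{-4\eta/5}}{K}.
\]

If $U\leq N^{\eta/10}$, there are $\ll U^2$ non-zero pairs $(i,j)$, and our sum is $\ll UN^{\eta/5}$ by the divisor bound. If $U>N^{\eta/10}$, the same bound holds for the terms with $j=0$. In this case $\lambda_1<1$, so that $0<|u|\leq X\leq N^3$. For fixed $j\neq0$ we divide by $(u,j)$ and apply \eqref{eq:NT}. The terms with $j\neq0$ then contribute
\[
\ll UL^{\varepsilon/2}\sum_{1\leq j\leq V}\tau((u,j))\leq UVL^{\varepsilon/2}\sum_{d|u}\frac1d\ll M'K^{-2}L^\varepsilon.
\]
Now sum over $M'=M,M/2,\ldots$, as long as $M'\geq1$.
\end{proof}

\begin{Lem}\label{lem:tail}
For $1\leq T\leq L$ we have
\[
\sum_{\substack{1\leq k\leq H\\|s(k)|>T}}|s(k)|^2\ll HL^\varepsilon T^{-2}.
\]
In particular, $\sum_{1\leq k\leq H}|s(k)|^2\ll HL^\varepsilon$.
\end{Lem}

\begin{proof}
Weyl differencing and the smoothness of $w$ give
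\[
|s(k)|^2\ll\sum_{|x|\leq4N}\big(1+N\|2xk\alpha\|\big)^{-3}.
\]
For $R\geq1$, the number of integer points at which the norm \eqref{eq:norm} is at most $R$ is $\ll R^2/\lambda(\theta,Y)$. It follows that $|s(k)|^2\ll\lambda(k\alpha,N)^{-1}$. By Lemma~\ref{lem:cusp}, the terms with $K<|s(k)|^2\leq2K$ contribute $\ll H(L^\varepsilon K^{-1}+N^{-\eta/2})$. We sum this over $K=2^jT^2\ll N$.
\end{proof}

Suppose that $\lambda(\theta,Y)>K^{-1}$. Then $\mathbb Z^2$ has a basis $(c_1,a_1),(c_2,a_2)$ whose vectors have norm at most $K$. We may assume that $c_1,c_2\geq0$ and that $c_1$ is odd. Put $(c,a)=(c_1+2c_2,a_1+2a_2)$ and $(d,b)=\pm(c_2,a_2)$. For the right choice of sign,
\begin{equation}\label{eq:basis}
\begin{gathered}
ad-bc=1,\qquad 2\nmid c,\qquad |d|\leq c,\qquad \frac{Y}{4K}\leq c\leq3KY,\\
|c\theta-a|\leq 3K/Y,\qquad|d\theta-b|\leq K/Y.
\end{gathered}
\end{equation}
Here the lower bound for $c$ follows from $1=c(d\theta-b)-d(c\theta-a)$. We fix one such choice, and denote by $\mathbf v(\theta,Y)$ the primitive column vector with entries $c,d$.

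In the next two lemmas, $Q$ and $P$ are powers of 2 with
\begin{equation}\label{eq:ranges}
z\leq Q,\qquad P<Z,\qquad\log P\geq(\log Q)^2.
\end{equation}
Note that every fixed power of $L$ is $Q^{o(1)}$. We set
\[
K=Q^{1/20},\qquad Y=NQ^{1/2},\qquad J=\Big[\frac{\log P}{2\log2Q}\Big].
\]
Let $\mathcal B$ be a set of $J$ primes in $(Q,2Q]$, and let $D$ be their product. Then $J\leq L$ and $D\leq P^{1/2}$. We shall show that the inequality
\begin{equation}\label{eq:good}
\Big|\sum_{q\in\mathcal B}s(qh)\Big|\leq10(\log Q)^{1/2}\Big(\sum_{q\in\mathcal B}|s(qh)|^2\Big)^{1/2}+1
\end{equation}
holds for most integers $h$ having a prime factor in $(P,2P]$.

\begin{Lem}\label{lem:signs}
There is a set $\mathcal E\subseteq(\mathbb Z/D\mathbb Z)^2$ with $|\mathcal E|\ll D^2L/Q$, such that \eqref{eq:good} holds whenever $\lambda(h\alpha,Y)>K^{-1}$ and $\mathbf v(h\alpha,Y)\bmod D\notin\mathcal E$.
\end{Lem}

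\begin{proof}
Take $a,b,c,d$ as in \eqref{eq:basis} with $\theta=h\alpha$, and suppose that $(c,D)=1$. Write
\[
h\alpha=\frac ac+\frac{\sigma}{N^2},\qquad h\beta=\frac{j+\xi}c,\qquad\rho=\frac Nc,\qquad\nu=\frac dc,
\]
where $j\in\mathbb Z$ and $0\leq\xi<1$. By \eqref{eq:basis} we have $|\sigma|,|\nu|\leq1$ and $Q^{-1}\leq\rho\leq1$. For $q\in\mathcal B$, Poisson summation modulo $c$ gives
\begin{multline*}
S(qh)=\rho\,e(qh\gamma)\sum_{\ell\in\mathbb Z}\;\sum_{x\bmod c}e\Big(\frac{qax^2+(qj+\ell)x}c\Big)\\
\times\int w(y)e\big(q\sigma y^2+(q\xi-\ell)\rho y\big)\,dy.
\end{multline*}
The Gauss sum equals
\[
\epsilon_c\,c^{1/2}\Big(\frac{qa}c\Big)\,e\Big(-\frac{\overline{4a}\,j^2q+\overline{2a}\,j\ell+\overline{4qa}\,\ell^2}{c}\Big),
\]
where $\epsilon_c\in\{1,i\}$ depends only on $c$, and bars denote inverses modulo $c$. Let $t_q$ solve $ct_q+d\equiv0\pmod{4q}$. Since $ad\equiv1\pmod c$, we may take $\overline{4qa}=(d+ct_q)/(4q)$. Quadratic reciprocity gives $(\frac qc)=(\frac cq)e((q-1)(c-1)/8)$. Altogether,
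\begin{equation}\label{eq:theta}
s(qh)=\kappa\Big(\frac cq\Big)\Phi_q(\mathbf x,t_q),\qquad\mathbf x=(\zeta,\mu,\nu,\sigma,\xi,\rho),
\end{equation}
where $\kappa$ and $\zeta,\mu\in[0,1]$ do not depend on $q$, where $|\kappa|=\rho^{1/2}\leq1$, and where
\[
\Phi_q(\mathbf x,t)=\sum_{\ell\in\mathbb Z}e\Big(q\zeta+\ell\mu-\frac{\ell^2(\nu+t)}{4q}\Big)\int w(y)e\big(q\sigma y^2+(q\xi-\ell)\rho y\big)\,dy.
\]
The residue of $t_q$ modulo 4 is also independent of $q$.

Now let $\mathbf x$ vary over the box $[-1,1]^5\times[Q^{-1},1]$. Integration by parts shows that the integral is $\ll(1+|\ell|Q^{-2})^{-4}$, and the same holds with $yw(y)$ or $y^2w(y)$ in place of $w(y)$. Differentiation with respect to a coordinate of $\mathbf x$ introduces a factor $\ll Q+\ell^2$. Hence the first partial derivatives of $\Phi_q$ are $\ll Q^6$. Fix a grid of mesh $Q^{-7}$ in the box. It has $\ll Q^{42}$ points, and moving $\mathbf x$ to the nearest one changes $\Phi_q$ by $\mathcal O(Q^{-1})$.

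Choose $(c,d)$ modulo $D$ uniformly at random subject to $(c,D)=1$. Fix a grid point $\mathbf x$ and a residue $t$ modulo 4, and define $t_q$ by $t_q\equiv t\pmod4$ and $ct_q+d\equiv0\pmod q$. Conditionally on all the $t_q$, the residue $c$ is still uniform among the units. So the symbols $(\frac cq)$, $q\in\mathcal B$, are independent signs of mean zero. Hoeffding's inequality \cite{Hoe}, applied to real and imaginary parts, shows that the probability of
\begin{equation}\label{eq:bad}
\Big|\sum_{q\in\mathcal B}\Big(\frac cq\Big)\Phi_q(\mathbf x,t_q)\Big|>R\Big(\sum_{q\in\mathcal B}|\Phi_q(\mathbf x,t_q)|^2\Big)^{1/2}
\end{equation}
is at most $4\exp(-R^2/2)$. We take $R=10(\log Q)^{1/2}$.

Let $\mathcal E$ consist of the pairs $(c,d)$ with $(c,D)>1$, together with those for which \eqref{eq:bad} holds for some grid point and some $t$. Then
\[
|\mathcal E|\ll D^2(JQ^{-1}+Q^{42-50})\ll D^2L/Q.
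\]
Outside $\mathcal E$, we obtain \eqref{eq:good} from \eqref{eq:theta}, because passing to the grid and back costs $\mathcal O(RJ/Q)=o(1)$.
\end{proof}

In the next lemma we count pairs of integers that fall into the same class, and bound the number of prime divisors of a non-zero integer attached to each pair. This is the principle of Gallagher's larger sieve \cite{Gal}; a similar count of pairs is used for small values of $\|\alpha n^2\|$ in \cite[Lemma 1]{SP}. Its application to the vectors $\mathbf v$ follows \cite[Lemma 5.1 and Proposition 5.2]{Hille}.

\begin{Lem}\label{lem:count}
The number of positive integers $h\leq H/Q$ which have a prime factor in $(P,2P]$ and violate \eqref{eq:good} is $\ll HQ^{-1-1/25}$.
\end{Lem}

\begin{proof}
Write $h=mp$ with a prime $p\in(P,2P]$ and $m\leq M:=H/(PQ)$, and put $Y_0=YP^{1/2}$. By Lemma~\ref{lem:cusp}, there are $\ll HL^\varepsilon/(QK)$ integers $h$ for which $\lambda(h\alpha,Y)\leq K^{-1}$ or $\lambda(m\alpha,Y_0)\leq K^{-1}$. We discard these. For $m\leq M$ with $\lambda(m\alpha,Y_0)>K^{-1}$, put $\mathbf u_m=\mathbf v(m\alpha,Y_0)$. This vector does not depend on $p$. By Lemma~\ref{lem:signs}, it suffices to count the remaining pairs $(m,p)$ with $\mathbf v(mp\alpha,Y)\bmod D\in\mathcal E$. We call these pairs bad.

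We first show that
\begin{equation}\label{eq:det}
0<|\det(\mathbf u_m,\mathbf u_{m'})|\leq N^3\qquad(m\neq m').
\end{equation}
The upper bound follows from \eqref{eq:basis}. If the determinant vanishes, the two vectors are equal, since they are primitive with positive first entries. Let $a_0,b_0,c_0,d_0$ and $a_0',b_0',c_0,d_0$ be the corresponding integers in \eqref{eq:basis}. Then $a_0d_0\equiv a_0'd_0\equiv1\pmod{c_0}$, so $a_0\equiv a_0'\pmod{c_0}$. Therefore
\[
\|(m-m')\alpha\|\leq\frac{6K}{c_0Y_0}\leq\frac{24K^2}{Y_0^2}\leq N^{-2}.
\]
But $0<|m-m'|\leq r/2$, so \eqref{eq:approx} gives $\|(m-m')\alpha\|\geq1/(2r)>N^{-2}$. This proves \eqref{eq:det}.

Next we relate $\mathbf u_m$ to $\mathbf v(mp\alpha,Y)$. Let $a,b,c,d$ be the integers in \eqref{eq:basis} for $(mp\alpha,Y)$, and define the integer matrix $G_0$ by
\[
\begin{pmatrix}pc&a\\pd&b\end{pmatrix}=G_0\begin{pmatrix}c_0&a_0\\d_0&b_0\end{pmatrix}.
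\]
Its determinant is $p$. Up to sign, one of its entries is
\[
pcb_0-ad_0=d_0(cmp\alpha-a)-pc(d_0m\alpha-b_0).
\]
By \eqref{eq:basis} this has modulus at most $27K^2P^{1/2}$, and the other three entries are bounded in the same way. The adjugate $G=pG_0^{-1}$ satisfies the same bound, and
\[
\det G=p,\qquad G\,\mathbf v(mp\alpha,Y)=\mathbf u_m.
\]
In particular, the image of $G$ modulo $p$ is the line in $\mathbb F_p^2$ spanned by $\mathbf u_m$.

Divide the integers $m$ into at most $D^2\leq P$ classes $\mathcal C$ according to the residue $\mathbf u$ of $\mathbf u_m$ modulo $D$, and fix one class. For each $\mathbf v\in\mathcal E$ that is non-zero modulo every $q\in\mathcal B$, the congruence $G\mathbf v\equiv\mathbf u\pmod D$ has $D^2$ solutions $G$ modulo $D$. Since $D\leq P^{1/2}$, the number of matrices $G$ that arise from bad pairs with $m\in\mathcal C$ is
\[
\ll|\mathcal E|D^2\big(K^2P^{1/2}/D\big)^4\ll LQ^{-3/5}P^2.
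\]
Each of these matrices determines a prime $p$ and a line $\mathfrak l\subset\mathbb F_p^2$. Let $W(p,\mathfrak l)$ be the number of $m\in\mathcal C$ with $\mathbf u_m\bmod p\in\mathfrak l$. The sum of $W(p,\mathfrak l)^2$ over all primes $p\in(P,2P]$ and all lines counts the triples $(m,m',p)$ with $p\mid\det(\mathbf u_m,\mathbf u_{m'})$. By \eqref{eq:det}, it is $\ll P|\mathcal C|+L|\mathcal C|^2$. By Cauchy's inequality, the number of bad pairs with $m\in\mathcal C$ is therefore
\[
\ll\big(LQ^{-3/5}P^2\big)^{1/2}\big(P|\mathcal C|+L|\mathcal C|^2\big)^{1/2}.
\]
Since $M\geq N^{2\eta}Z^{-2}\geq P^2$, we have $\sum_{\mathcal C}(P|\mathcal C|)^{1/2}\leq PM^{1/2}\leq M$. So the total number of bad pairs is $\ll LQ^{-3/10}PM=LHQ^{-13/10}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
Split $(z,Z]$ into dyadic intervals. If $k$ has a prime factor in $(z,Z]$, let $(Q,2Q]$ and $(P,2P]$ be the first and the last interval containing one. We then say that $k$ has type $(Q,P)$, and put
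\[
\vartheta(k)=\min\Big(1,\frac{\log Q}{(\log P)^{1/2}}\Big).
\]
For all other $k$ put $\vartheta(k)=1$. Let $T=L^{1/8}$, and define
\[
g(k)=\begin{cases}T+T^{-1}|s(k)|^2&\text{if }|s(k)|>T,\\T&\text{otherwise.}\end{cases}
\]
We claim that
\begin{equation}\label{eq:claim}
\sum_{1\leq k\leq H'}s(k)\ll\sum_{1\leq k\leq H}\vartheta(k)g(k)+\frac HL.
\end{equation}

Since $|s(k)|\leq g(k)$, only types satisfying \eqref{eq:ranges} need to be considered. Fix such a type. Let $\omega(k)$ be the number of primes in $(Q,2Q]$ dividing $k$. Let $\mathcal H$ be the set of positive integers $h\leq H/Q$ with a prime factor in $(P,2P]$, but none in $(z,Q]\cup(2P,Z]$. The sum of $s(k)$ over the $k\leq H'$ of type $(Q,P)$ equals
\begin{equation}\label{eq:bilinear}
\sum_{h\in\mathcal H}\;\sum_{\substack{Q<q\leq2Q\\qh\leq H'}}\frac{s(qh)}{\omega(qh)},
\end{equation}
where $q$ runs over primes. For each $k$, the weights $1/\omega(k)$ of its representations $k=qh$ add up to 1.

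Group the primes in $(Q,2Q]$ into blocks $\mathcal B$ of $J$ consecutive primes, leaving fewer than $J$ over. Call $(h,\mathcal B)$ regular if \eqref{eq:good} holds, and if $qh\leq H'$ and $q\nmid h$ for all $q\in\mathcal B$. For given $h$, at most one block is cut by the condition $qh\leq H'$, and at most $L$ blocks contain a divisor of $h$. By Lemma~\ref{lem:count}, the number of terms of \eqref{eq:bilinear} that do not belong to a regular pair is
\[
\ll L^2HQ^{-1}+Q\cdot HQ^{-1-1/25}\ll HQ^{-1/25}.
\]
By Cauchy's inequality and Lemma~\ref{lem:tail}, these terms contribute $\ll HL^\varepsilon Q^{-1/50}$. As $Q\geq z$, their contribution over all $\mathcal O(L^2)$ types is $\ll H/L$.

For a regular pair, $\omega(qh)=\omega(h)+1$ is constant on $\mathcal B$. The inequality $(x^2+y)^{1/2}\leq x+y/x$ with $x=J^{1/2}T$ gives
\[
\Big(\sum_{q\in\mathcal B}|s(qh)|^2\Big)^{1/2}\leq J^{-1/2}\sum_{q\in\mathcal B}g(qh),
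\]
and the right-hand side is at least 1. Since $(J^{-1}\log Q)^{1/2}\ll\vartheta(qh)$, we infer from \eqref{eq:good} that
\[
\sum_{q\in\mathcal B}\frac{s(qh)}{\omega(qh)}\ll\sum_{q\in\mathcal B}\frac{\vartheta(qh)g(qh)}{\omega(qh)}.
\]
Summing over regular pairs and over types proves \eqref{eq:claim}.

It remains to estimate the mean value of $\vartheta$. Let $u\leq v\leq L$ be powers of 2. An integer of type $(Q,P)$ with $u\leq\log Q<2u$ and $v\leq\log P<2v$ has $\vartheta(k)\ll uv^{-1/2}$, and has no prime factor in $(z,e^u]\cup(2e^{2v},Z]$. For any set of primes $p\leq H$, the upper bound sieve shows that $\ll H\prod(1-1/p)$ integers up to $H$ are divisible by none of them. Hence the number of such $k\leq H$ is
\[
\ll H\,\frac{\log z}u\cdot\frac vL.
\]
In the same way, $\ll HL^{-1}\log z$ integers have no prime factor in $(z,Z]$. Thus
\[
\sum_{1\leq k\leq H}\vartheta(k)\ll\frac{H\log z}L\Big(1+\sum_{u,v}v^{1/2}\Big)\ll HL^{-1/2+2\varepsilon}.
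\]
We insert this bound and Lemma~\ref{lem:tail} into \eqref{eq:claim}, and obtain
\[
\sum_{1\leq k\leq H'}s(k)\ll HL^{2\varepsilon}\big(TL^{-1/2}+T^{-3}\big)\ll HL^{-3/8+2\varepsilon}.
\]
Since $\varepsilon$ is arbitrary, this completes the proof.
\end{proof}

The terms with $k$ prime are estimated in absolute value in this argument. Saving a power of $N$ would require cancellation among these terms as well.

\begin{thebibliography}{99}
\bibitem{Baker} R. C. Baker, \emph{Diophantine Inequalities}, Clarendon Press, Oxford, 1986.
\bibitem{Gal} P. X. Gallagher, A larger sieve, \emph{Acta Arith.} 18 (1971), 77--81.
\bibitem{Hei} H. Heilbronn, On the distribution of the sequence $n^2\theta$ (mod 1), \emph{Quart. J. Math. Oxford} 19 (1948), 249--256.
\bibitem{Hille} T. Hille, Pair correlation of quadratic sequences at the mean spacing, preprint (2026), arXiv:2612.42214.
\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.
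\bibitem{Katai} I. K\'atai, A remark on a theorem of H. Daboussi, \emph{Acta Math. Hungar.} 47 (1986), 223--225.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, Multiplicative functions in short intervals, \emph{Ann. of Math.} 183 (2016), 1015--1056.
\bibitem{NT} M. Nair and G. Tenenbaum, Short sums of certain arithmetic functions, \emph{Acta Math.} 180 (1998), 119--144.
\bibitem{SP} J.-C. Schlage-Puchta, The exponential sum over squarefree integers, \emph{Acta Arith.} 115 (2004), 265--268.
\bibitem{Sch} W. M. Schmidt, \emph{Small Fractional Parts of Polynomials}, CBMS Regional Conf. Ser. in Math. 32, Amer. Math. Soc., 1977.
\bibitem{Ten} G. Tenenbaum, Sur la concentration moyenne des diviseurs, \emph{Comment. Math. Helv.} 60 (1985), 411--428.
\bibitem{Vin} I. M. Vinogradov, Analytischer Beweis des Satzes \"uber die Verteilung der Bruchteile eines ganzen Polynoms, \emph{Bull. Acad. Sci. USSR} (6) 21 (1927), 567--578.
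\bibitem{Weyl} H. Weyl, \"Uber die Gleichverteilung von Zahlen mod.\ Eins, \emph{Math. Ann.} 77 (1916), 313--352.
\bibitem{Zah} A. Zaharescu, Small values of $n^2\alpha$ (mod 1), \emph{Invent. Math.} 121 (1995), 379--388.
\end{thebibliography}
\end{document}
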